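# Degree Reduction via Exchangeability with Applications to Clustering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a framework for exploiting moments of logarithmic order in polynomial time, for mixtures of $k$ translates of a noise distribution on $\mathbb R^d$ that can be sampled. For spherical Gaussians, we recover the means and weights in time polynomial in $d$, $k$, the inverse accuracy, and a condition number that is itself a lower bound on the sample complexity. This gives polynomial time at separation $\alpha\sqrt{\log k}$ for every constant $\alpha>0$, and nearly Bayes-optimal clustering of every clusterable mixture. For arbitrary subexponential noise, we cluster in polynomial time at separation $O(\log k)$, which is optimal. For noise with $t$ bounded moments, we cluster at separation $k^{O(1/t)}\log k$, and the exponent of the running time does not depend on $t$. We need no sum-of-squares certificate, no Poincaré inequality, and no bound on the diameter of the means.

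## 1 Introduction

Algorithms for clustering high-dimensional mixtures trade separation against the order of the moments they use. Steurer and Tiegel [ST21], speeding up [HL18, KSS18] and matching the running time of [DKS18], cluster $k$ spherical Gaussians whose means are $k^{O(1/t)}\sqrt t$ apart in time $k^{O(1)}d^{O(t)}$. Logarithmic separation requires $t\approx\log k$, where this bound is quasi-polynomial. In this work we remove $t$ from the exponent for every noise distribution that can be sampled. For Gaussians, we also replace the separation hypothesis by a statistically necessary one.

**Clustering.** We observe independent copies of $Y=\mu_I+W$. The label $I$ takes at most $k$ values, where $k\ge2$ is known, and each value $j$ has probability $w_j\ge1/k$. The noise $W\in\mathbb R^d$ is centered and independent of $I$. The separation is $\Delta=\min_{i\ne j}\|\mu_i-\mu_j\|$. We want to estimate the means and to label samples. For standard Gaussian noise, Regev and Vijayaraghavan [RV17] showed that estimating the means at separation $o(\sqrt{\log k})$ can require superpolynomially many samples.

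**Previous work on Gaussian mixtures.** Liu and Li [LL22] asked whether every clusterable mixture of spherical Gaussians can be clustered in polynomial time. They achieved this for $\Delta\ge\log^{1/2+c}k$, for any fixed $c>0$. Diakonikolas and Kane [DK24] reached $\Delta\ge C\sqrt{\log k}$ for a large constant $C$, assuming that the means have diameter $O(\Delta)$. Recently, Do and Dao [DD26] gave a polynomial-time improper density estimator that needs neither separation nor bounded diameter. Their algorithm first locates the means to within $O(\sqrt{\log(dk)})$. We therefore regard separation $C\sqrt{\log k}$ with *large* $C$ as known.

**Previous work on other noise distributions.** Sum-of-squares algorithms require certifiably bounded moments. Certificates exist for subgaussian [DHPT24] and log-concave [Sto26] distributions, and the question is open for subexponential ones. These algorithms take quasi-polynomial time at polylogarithmic separation. Given samples of the noise, Liu and Li [LL22] achieve polynomial time for $\Delta\ge\log^{1+c}k$, provided that the noise satisfies a Poincaré inequality and the means have diameter $\Delta^{O(1)}$. Kalavasis, Kothari, Li and Zampetakis [KKLZ26] estimate the means at arbitrarily small polynomial separation, provided that the characteristic function of the noise has a polynomial lower bound.

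### 1.1 Results

Let $\nu_j$ be the density of $\mathcal N(\mu_j,\mathrm{Id})$. The *condition number* $\kappa$ of the means is the least number such that
$$\|a\|_\infty\le\kappa\,\Big\|\sum_j a_j\nu_j\Big\|_{L^1}\qquad\text{for all real vectors }a .$$
Even when the means are known, estimating the weights takes $\Omega(\kappa)$ samples (Theorem 7.1). We show that polynomially more time suffices to find both.

**Theorem 1.1 (Gaussian mixtures).** *There is an algorithm that, given $k$, $\varepsilon$, a bound $K\ge\kappa$, and samples from $\sum_jw_j\mathcal N(\mu_j,\mathrm{Id})$, runs in time $\mathrm{poly}(d,k,K,1/\varepsilon)$. With probability at least $0.99$ it outputs pairs $(\hat\mu_j,\hat w_j)$ that satisfy, up to relabelling, $\|\hat\mu_j-\mu_j\|\le\varepsilon$ and $|\hat w_j-w_j|\le\varepsilon$. Moreover,*
$$\log\kappa=O\big(\log k+\Delta^{-2}\log^2k\big).$$

**Corollary 1.2.** *For spherical Gaussian mixtures, the following hold with probability at least $0.99$.*

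1. *For every $\alpha>0$, if $\Delta\ge\alpha\sqrt{\log k}$, we learn the parameters to accuracy $\varepsilon$ in time $\mathrm{poly}(d/\varepsilon)\cdot k^{O(1+1/\alpha^2)}$.*
2. *Suppose some classifier, which may know the parameters, labels each component correctly with probability at least $1/2+\varepsilon$. Then in time $\mathrm{poly}(d,k,1/\varepsilon)$ we find a classifier whose error, up to relabelling, is within $\varepsilon$ of the Bayes error.*

The first part is the exact converse of the lower bound in [RV17]. The second answers the question of Liu and Li with no loss in the separation, not even a constant factor.

For general noise we prove the following.

**Theorem 1.3 (Arbitrary noise).** *There is an absolute constant $C$ with the following property. Suppose we can sample from the noise, and that one of these conditions holds for all unit vectors $u$, with known $\sigma$ and $t$:*

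* *$\mathbb E\,e^{|\langle u,W\rangle|/\sigma}\le2$. In this case let $\Lambda=C\sigma\log k$.*
* *$\mathbb E|\langle u,W\rangle|^t\le\sigma^t$, where $t\ge4$. In this case let $\Lambda=C\sigma k^{C/t}\log k$.*

*There is an algorithm running in time $(kd)^{C}$ that, with probability at least $0.99$, outputs a list within Hausdorff distance $\Lambda$ of the set of means. If $\Delta\ge4\Lambda$, it also outputs $\hat\mu_j$ with $\|\hat\mu_j-\mu_j\|\le\sigma/k$, up to relabelling. Assigning a fresh sample to the nearest $\hat\mu_j$ then errs with probability at most $1/k$.*

The first case includes all isotropic log-concave distributions and all Poincaré distributions. Compared with [LL22], it improves $\log^{1+c}k$ to $\log k$ and drops both the Poincaré and the diameter assumptions. For clustering, separation $\Omega(\sigma\log k)$ is necessary in the first case, and $\Omega(\sigma k^{1/t})$ is necessary in the second (Theorem 7.2).

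Some knowledge of the noise appears unavoidable. For Gaussians with a common *unknown* covariance $\Sigma\preceq\mathrm{Id}$ and separation $k^{1/t}$, statistical query algorithms have complexity $d^{\Omega(t)}$ [DKPZ23]. Accordingly, we do not improve on [ST21] for components with different unknown shapes, and we do not treat robust moment estimation. We also leave one gap open. For subgaussian noise that is not Gaussian, separation $O(\sqrt{\log k})$ is statistically sufficient, but we only reach $O(\log k)$.

## 2 Techniques

We start from the implicit moment method of Liu and Li [LL22], which was developed further in [DK24]. On $k$ means, the polynomials of any degree span at most $k$ dimensions. One can therefore raise the degree by one, compress back to $k$ polynomials, and repeat. The difficulty is to estimate these polynomials from noisy samples, and this is where earlier work uses Gaussianity or a Poincaré inequality.

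We work instead with arbitrary bounded functions $f$ of a noisy sample. We track only the *profile* of $f$, which is its list of conditional expectations given the label. Two operations act on profiles for every noise distribution.

The first is multiplication. If $Z_1,\dots,Z_{n+1}$ are i.i.d. and $y=\mu+Z_1+\dots+Z_n$, then exchangeability gives
$$\mathbb E\big[(y-nZ_{n+1})\,f(y+Z_{n+1})\big]=\mu\cdot\mathbb E f(y+Z_{n+1}).$$
Thus we can multiply a profile by a linear function of the mean, at the price of one copy of the noise. To control the variance, we average over a pool of $O(\log k)$ copies. The pool is shared by all steps, so the nested averages can be computed by dynamic programming over its polynomially many subsets.

The second is the inner product of two profiles. This would be easy to estimate from two independent samples with the same label. We can only generate two samples that also share part of their noise. The Hoeffding decomposition [Hoe48] lets us extrapolate to zero shared noise with exponentially small bias. Extrapolating from added noise is in the spirit of [CS94].

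Both operations apply to arbitrary functions. We may therefore truncate after every step, which makes all estimates concentrate. We may also begin with the indicator of a region, which suppresses distant means. Localization of this kind appears in population recovery [LZ15, DST16] and, for Gaussian mixtures, in [DD26].

The result is a small space of functions that can concentrate the mixture near any one mean. Optimizing over this space is an eigenvalue problem. We use it first to halve the error of a list of mean estimates repeatedly, and then, for Gaussians, to isolate single components.

## 3 Preliminaries

Logarithms are to base 2. We count arithmetic operations on real numbers and treat symmetric eigendecomposition as a polynomial-time primitive. The letter $C$ denotes absolute constants that may change between occurrences. The lemmas of this section are proved in Appendix A.

### 3.1 Standard form

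**Definition 3.1.** Let $m\ge\log k$ be an integer and let $N=20m$. A mixture is in *$m$-standard form* if $W=Z_1+\dots+Z_m$, where $Z_1,Z_2,\dots$ are i.i.d., centered, and can be sampled. Put $X_u=\sum_{l=1}^N|\langle u,Z_l\rangle|$. A number $L$ is a *tail scale* if, for every unit vector $u$,
$$\mathbb E\big[(X_u/L)^4\,\mathbf 1\{X_u>L\}\big]\le2^{-m}.\tag{3.1}$$

In particular, $\mathbb EX_u^4\le2L^4$, and $\Pr[X_u>s]\le2^{-m}(L/s)^4$ for $s\ge L$. We put any mixture in standard form by adding $m-1$ fresh copies of the noise to each sample. A Gaussian mixture is already in standard form, with $Z_l\sim\mathcal N(0,\mathrm{Id}/m)$.

**Lemma 3.2.** *The following are tail scales, where the conditions range over unit vectors $u$:*

* *$L=20m\sigma$, if $\mathbb Ee^{|\langle u,Z_1\rangle|/\sigma}\le2$;*
* *$L=20m\sigma2^{m/t}$, if $\mathbb E|\langle u,Z_1\rangle|^t\le\sigma^t$ and $t\ge4$;*
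* *$L=40\sqrt m$, if $Z_1\sim\mathcal N(0,\mathrm{Id}/m)$.*

The next lemma is the familiar spectral projection [VW04]. Projecting preserves tail scales, so it lets us assume $d\le k$.

**Lemma 3.3.** *In time $\mathrm{poly}(d)2^{O(m)}$ we can find, with probability at least $1-2^{-m}$, a subspace of dimension at most $k$ within distance $2^{-m}L$ of every mean.*

### 3.2 Polynomials on nearby means

A finite set $\mathcal C$ is a *$\rho$-cover* if every mean is within $\rho$ of a point of $\mathcal C$. Fix $c\in\mathcal C$ and define
$$J=\{j:\|\mu_j-c\|\le10\rho\},\qquad \xi_j=(\mu_j-c)/\rho .$$
Call $i$ *central* if $\|\mu_i-c\|\le\rho$. Given a central $i$, put $x_j=(\mu_j-\mu_i)/(11\rho)$, so that $\|x_j\|\le1$ on $J$.

For $q:J\to\mathbb R$, let $\|q\|_{i,T}$ be the least value of $\sum_{s=0}^T\|A_s\|_F$ over tensors $A_s$ satisfying
$$q(j)=\sum_{s=0}^T\langle A_s,x_j^{\otimes s}\rangle\qquad\text{for all }j\in J .$$
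Then $|q(j)|\le\|q\|_{i,T}$. Taking tensor products shows that $\|qq'\|_{i,T+T'}\le\|q\|_{i,T}\|q'\|_{i,T'}$.

**Lemma 3.4.** *Let $i$ be central, $0<\delta\le1/2$, and $s\ge1$ an integer. There is $\phi:J\to[-1,1]$ with $\phi(i)=1$ and $\|\phi\|_{i,2s}\le11^s\sqrt k$, such that $|\phi(j)|\le2e^{-2s\delta}$ whenever $\|x_j\|\ge\delta$.*

For nonzero $g\in\mathbb R^J$, let $\mathbb E_g$ denote expectation over $j\in J$ drawn with probability proportional to $w_jg_j^2$. If $g_i\ge1/3$, then under this distribution
$$\Pr\big[\,|g_j|\le\gamma\,\big]\le9k\gamma^2 .\tag{3.2}$$

## 4 Degree reduction via exchangeability

Fix a sufficiently large absolute constant $C_0\ge300$ and put $T=\lfloor m/C_0\rfloor$. Call $q$ *simple at $i$* if $\|q\|_{i,T}\le2^{m/100}$. When $m\ge C_0\log k$, the function of Lemma 3.4 is simple as soon as $2s\le T$. For a polynomial $h$, let $\|h\|_1$ be the sum of the absolute values of its coefficients.

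**Theorem 4.1.** *Consider a mixture in $m$-standard form with $d\le k$, $m\ge C_0\log k$ and tail scale $L$. We are given a $\rho$-cover $\mathcal C$ with $\rho\ge L$ and $|\mathcal C|\le2^{m-1}$, and a point $c\in\mathcal C$. There is an algorithm running in time $2^{O(m)}$ that, with probability at least $1-2^{-3m}$, implicitly constructs a subspace $\mathcal V\subseteq\mathbb R^J$ with the following properties.*

1. *There are $\omega_j\in[0,1]$, with $\omega_i\ge1/2$ for all central $i$, such that for every central $i$ and every $q$ simple at $i$, some $g\in\mathcal V$ satisfies $|g_j-\omega_jq(j)|\le2^{-m/25}$ on $J$.*
2. *For this $g$ there is $\psi:\mathbb R^d\to[-2^m,2^m]$ with $\mathbb E\psi(\mu_j+W)=g_j$ for $j\in J$, and $|\mathbb E\psi(\mu_j+W)|\le2^{-m/5}$ for $j\notin J$.*
3. *Suppose $\mathcal V\neq\{0\}$. Given any polynomial $h$ of degree at most 2, the algorithm selects in time $\mathrm{poly}(k)$ some $g\in\mathcal V$ with $\sum_jw_jg_j^2=1$ that minimizes $\mathbb E_gh(\xi_j)$ over $\mathcal V\setminus\{0\}$, up to error $2^{-m/5}\|h\|_1$. It reports $\mathbb E_gh(\xi_j)$ with the same error. It also reports $\mathbb E_g\xi_j$ and $\sum_jw_jg_j$, with error $2^{-m/5}$.*

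We defer the proof to Appendix B. For $m=O(\log k)$, the theorem lets us reweight the mixture by polynomials of degree $\Omega(\log k)$ in polynomial time. Writing down the corresponding moments would take time $d^{\Omega(\log k)}$.

## 5 Clustering

In this section we prove Theorem 1.3.

### 5.1 Estimating the mean behind each sample

As in [ST21], we first estimate, for each sample, the mean that generated it. This step needs no separation.

**Theorem 5.1.** *There is an absolute constant $C_1\ge C_0$ with the following property. Consider a mixture in $m$-standard form with $d\le k$, $m\ge C_1\log k$ and tail scale $L$. Draw $n=\lceil2^{m/4}\rceil$ samples $Y_r=\mu_{I_r}+W_r$. In time $2^{O(m)}$ we can compute $c_1,\dots,c_n$ such that, with probability at least $0.999$, every label occurs at least $n/(2k)$ times and $\|c_r-\mu_{I_r}\|\le10L$ for all $r$.*

*Proof.* The claim about labels follows from Chebyshev's inequality. By (3.1), except with probability $2kn2^{-m}$, all $r$ and $j$ satisfy
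$$\|W_r\|\le\sqrt k\,L,\qquad|\langle W_r,\mu_j-\mu_{I_r}\rangle|\le L\,\|\mu_j-\mu_{I_r}\|.\tag{5.1}$$
We maintain the invariant $\|c_r-\mu_{I_r}\|\le\rho$ for all $r$, starting from $c_r=Y_r$ and $\rho=\sqrt kL$. In particular, the $c_r$ form a $\rho$-cover.

While $\rho>10L$, we do the following for each $r$. Apply Theorem 4.1 with this cover, with $c=c_r$ and with fresh samples. Minimize
$$h(\xi)=\|\xi-(Y_r-c)/\rho\|^2,$$
which has $\|h\|_1\le9k$. The next value of $c_r$ is the reported value of $c+\rho\,\mathbb E_g\xi_j=\mathbb E_g\mu_j$. After treating all $r$, halve $\rho$. There are $O(\log k)$ rounds, so all calls succeed except with probability $2^{-m}$.

It remains to check the invariant. Let $i=I_r$, which is central, and let $D_j=\|\mu_j-\mu_i\|$. We have $\rho^2h(\xi_j)-\|W_r\|^2=D_j^2-2\langle W_r,\mu_j-\mu_i\rangle$. Hence (5.1) gives
$$\tfrac12D_j^2-2L^2\le\rho^2h(\xi_j)-\|W_r\|^2\le2D_j^2+L^2.\tag{5.2}$$
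Apply property 1 to the function of Lemma 3.4 with $\delta=1/110$ and $s=\lfloor T/2\rfloor$. We obtain $g^*\in\mathcal V$ with $g^*_i\ge1/3$, such that $|g^*_j|\le2e^{-s/55}+2^{-m/25}$ whenever $D_j\ge\rho/10$. Since $D_j\le11\rho$ on $J$, (3.2) shows that $\mathbb E_{g^*}D_j^2\le0.011\rho^2$ if $C_1$ is large.

For the selected $g$, property 3 and (5.2) now give
$$\mathbb E_gD_j^2\le4\,\mathbb E_{g^*}D_j^2+6L^2+18k\,2^{-m/5}\rho^2\le\rho^2/9 .$$
Thus $\|\mathbb E_g\mu_j-\mu_i\|\le\rho/3$, and the reported point is within $\rho/2$ of $\mu_i$. ∎

### 5.2 From estimates to clusters

*Proof of Theorem 1.3.* Take $m=\lceil C_1\log k\rceil$, and put the mixture in standard form by adding noise. With $L$ from Lemma 3.2, we have $11L\le\Lambda$ for a large enough $C$. Apply Lemma 3.3, project, and apply Theorem 5.1. Each $c_r$ is within $11L$ of the original mean $\mu_{I_r}$, and every label occurs. This gives the list.

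Now suppose $\Delta\ge4\Lambda\ge44L$. Then $\|c_r-c_{r'}\|\le20L$ holds exactly when $I_r=I_{r'}$, so we know the true partition of the $n$ samples. Let $\hat\mu_j$ be the average of the projected samples in part $j$, taken before noise was added. The original noise has covariance at most $2\sigma^2\mathrm{Id}$. By Markov's inequality, except with probability $16k^5/n$, every $\hat\mu_j$ is within $\sigma/(2k)$ of its projected mean. The projection moves each mean by at most $2^{-m}L\le\sigma/(2k)$.

Finally, consider a fresh sample $\mu_i+Z$ of the original mixture. It can be assigned to $\hat\mu_j$ with $j\ne i$ only if $\langle Z,u\rangle\ge\Delta/2-2\sigma/k>L$, where $u$ is the unit vector along $\hat\mu_j-\hat\mu_i$. By (3.1), the error probability is at most $k2^{-m}\le1/k$. ∎

## 6 Parameter estimation for Gaussians

In this section we prove Theorem 1.1 and Corollary 1.2. Since $\|\nu_i-\nu_j\|_{L^1}\le\|\mu_i-\mu_j\|$, we have $\Delta\ge1/\kappa$. We may assume $\varepsilon\le1/(10K)$. Set
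$$t=\lceil C\log(kK/\varepsilon)\rceil,\qquad m=\lambda t,\qquad\gamma=2^{-t/2}.$$
Here $\lambda\ge C_1$ is a large integer constant, and $C$ is chosen large after $\lambda$. The tail scale is $L=40\sqrt m$.

First apply Lemma 3.3. Moving each mean by $2^{-m}L$ changes $\|\sum_ja_j\nu_j\|_{L^1}$ by at most $k2^{-m}L\|a\|_\infty\le\|a\|_\infty/(2K)$. So from now on $d\le k$, $\kappa\le2K$ and $\Delta\ge1/(2K)$. Theorem 5.1 provides a $\rho$-cover $\mathcal C$ with $\rho=400\sqrt m$. We apply Theorem 4.1 at every $c\in\mathcal C$. The resulting spaces isolate individual components, by the following lemma, whose proof is given after that of the theorem.

**Lemma 6.1.** *For every central $i$, the space $\mathcal V$ contains $g$ with $g_i\ge1/3$ and $|g_j|\le\gamma$ for all $j\in J\setminus\{i\}$.*

*Proof of Theorem 1.1.* Choose a uniformly random unit vector $\theta$. For each fixed unit vector $e$ we have $\Pr[|\langle\theta,e\rangle|\le a]\le a\sqrt d$. Hence, with probability at least $0.999$,
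$$|\langle\theta,\mu_j-\mu_{j'}\rangle|/\rho\ \ge\ \beta:=\frac1{2000Kk^3\rho}\qquad\text{for all }j\ne j'.$$
For each $c\in\mathcal C$ and each $z\in\gamma\mathbb Z\cap[-2,2]$, minimize $h(\xi)=(\langle\theta,\xi\rangle-z)^2$. This polynomial has $\|h\|_1\le9k$. *Accept* the pair $(c,z)$ if the reported value is at most $2000k\gamma^2$. For an accepted pair, record the reported values of $c+\rho\,\mathbb E_g\xi_j$ and $(\sum_jw_jg_j)^2$.

Every accepted pair describes a component. Indeed, its true value is at most $3000k\gamma^2$, and at most one $j$ has $|\langle\theta,\xi_j\rangle-z|<\beta/2$. By Markov's inequality, such a $j$ exists and
$$w_jg_j^2\ge1-\zeta,\qquad\text{where }\zeta=12000k\gamma^2/\beta^2 .$$
The first recorded value is therefore within $\rho(20\zeta+2^{-m/5})$ of $\mu_j$. By Cauchy–Schwarz, $|\sum_{l\ne j}w_lg_l|\le\sqrt\zeta$. So the second is within $O(\sqrt\zeta+2^{-m/5})$ of $w_j$. By the choice of $t$, both errors are at most $\varepsilon/2$.

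Every component $i$ is described by an accepted pair. Choose $c$ for which $i$ is central, and $z$ within $\gamma$ of $\langle\theta,\xi_i\rangle$. We have $h(\xi_j)\le144$ on $J$. By (3.2), the vector of Lemma 6.1 has value at most $\gamma^2+144\cdot9k\gamma^2\le1300k\gamma^2$, so the pair is accepted. It describes $i$ because $\gamma<\beta/2$.

Including the projection error, every recorded point is within $\varepsilon$ of its original mean. These means are at least $10\varepsilon$ apart, so we can discard duplicates. The total time is $\mathrm{poly}(d)2^{O(m)}=\mathrm{poly}(d,k,K,1/\varepsilon)$.

It remains to bound $\kappa$, for which we use new parameters. Restricting to the span of the means does not change $\kappa$, so assume $d\le k$. Let $m=\lceil C(\log k+\Delta^{-2}\log^2k)\rceil$ and $\rho=40\sqrt m$. Take $\mathcal C$ to be the set of means and $c=\mu_i$. In Lemma 3.4, choose
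$$\delta=\min\{1/2,\ \Delta/(11\rho)\},\qquad s=\lceil\ln(40k)/\delta\rceil .$$
Then $s=O((1+\sqrt m/\Delta)\log k)$, so $2s\le T$ for large $C$. The algorithm of Theorem 4.1 succeeds with positive probability. Properties 1 and 2 therefore give a function $\psi_i$, bounded by $2^m$, with $\int\psi_i\nu_i\ge1/3$ and $|\int\psi_i\nu_j|\le1/(20k)$ for $j\ne i$.

If $|a_i|=\|a\|_\infty=1$, testing against $\psi_i$ gives $2^m\|\sum_ja_j\nu_j\|_{L^1}\ge1/3-1/20$. Hence $\kappa\le2^{m+2}$. ∎

*Proof of Lemma 6.1.* By the Hahn–Banach theorem, there is $\psi$ with $|\psi|\le\kappa$ and $\int\psi\nu_j=\mathbf 1\{j=i\}$. Let $G$ be a standard Gaussian vector, and let $\hat\psi_\alpha$ be the coefficients of $\psi(\mu_i+\cdot)$ in the orthonormal Hermite basis. The Hermite generating function gives
$$\mathbb E\,\psi(\mu_i+x+G)=\sum_\alpha\hat\psi_\alpha\frac{x^\alpha}{\sqrt{\alpha!}}=\sum_{s\ge0}\langle A_s,x^{\otimes s}\rangle .$$
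The symmetric tensors $A_s$ satisfy $\|A_s\|_F^2=\sum_{|\alpha|=s}\hat\psi_\alpha^2/s!\le\kappa^2/s!$.

Define $\chi(j)=\sum_{s\le t}\langle A_s,(\mu_j-\mu_i)^{\otimes s}\rangle$, so that $\chi(i)=1$. If $j\ne i$ and $\|\mu_j-\mu_i\|\le\sqrt t/4$, then the full series vanishes, and
$$|\chi(j)|\le\kappa\sum_{s>t}\Big(\frac{et}{16s}\Big)^{s/2}\le\kappa2^{-t}.$$
Also $11\rho=4400\sqrt{\lambda t}$, $t^s/s!\le e^t$ and $\kappa\le2^t$. For large $\lambda$ these give
$$\|\chi\|_{i,t}\le\kappa(t+1)\big(4400\sqrt{e\lambda}\big)^t\le\lambda^t .$$

Take $\phi$ from Lemma 3.4 with
$$\delta=\frac{\sqrt t}{44\rho}=\frac1{17600\sqrt\lambda},\qquad s=\Big\lceil\frac{t\ln(2\lambda)}{\delta}\Big\rceil=O(t\sqrt\lambda\log\lambda).$$
If $\|\mu_j-\mu_i\|\ge\sqrt t/4$, then $|\phi(j)\chi(j)|\le2(2\lambda)^{-2t}\lambda^t\le2^{-t}$. Thus $q=\phi\chi$ equals $1$ at $i$ and has magnitude at most $\kappa2^{-t}$ elsewhere on $J$.

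Since $m=\lambda t$, for large $\lambda$ we have $t+2s\le T$ and $\lambda^t11^s\sqrt k\le2^{m/100}$. So $q$ is simple at $i$. The lemma follows from property 1, because $\kappa2^{-t}+2^{-m/25}\le\gamma$. ∎

*Proof of Corollary 1.2.* The first part follows from the bound on $\kappa$. For the second, let $M_{ji}$ be the probability that the given classifier assigns label $i$ to component $j$. Then
$$\Big\|\sum_ja_j\nu_j\Big\|_{L^1}\ge\sum_i\Big|\sum_ja_jM_{ji}\Big|\ge\sum_j|a_j|(2M_{jj}-1)\ge2\varepsilon\|a\|_\infty ,$$
so $\kappa\le1/(2\varepsilon)$. Run Theorem 1.1 with accuracy $\varepsilon/(Ck)$. The measures $\hat w_j\mathcal N(\hat\mu_j,\mathrm{Id})$ then differ from $w_j\nu_j$ by at most $\varepsilon/2$ in total $L^1$ norm. Their Bayes classifier has excess error at most $\varepsilon$. ∎

## 7 Information-theoretic lower bounds

We now show that the dependence on $\kappa$ in Theorem 1.1 is necessary. We also show that the separations in Theorem 1.3 are needed for clustering, up to constants and, in the second case, a logarithmic factor and the constant in the exponent.

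**Theorem 7.1.** *Fix $k$ known means with condition number $\kappa\ge4$. Estimating the weights of a Gaussian mixture on these means to within $1/(16k)$, with probability $0.9$, requires $\Omega(k\kappa)$ samples. This holds even if all weights are at least $1/(2k)$.*

*Proof.* Choose $a$ with $\|a\|_\infty=1$ and $\|\sum_ja_j\nu_j\|_{L^1}=1/\kappa$. Then $|\sum_ja_j|\le1/\kappa$. Subtracting the average entry gives $a'$ with sum zero, $3/4\le\|a'\|_\infty\le5/4$, and $\|\sum_ja'_j\nu_j\|_{L^1}\le2/\kappa$. The weights $1/k$ and $1/k+a'_j/(4k)$ differ by at least $3/(16k)$ in some coordinate. The corresponding mixtures have total variation distance at most $1/(4k\kappa)$. ∎

**Theorem 7.2.** *There is a uniform mixture satisfying the first condition of Theorem 1.3, with $\Delta=\Omega(\sigma\log k)$, on which every classifier succeeds with probability at most $k^{-1/2}$. There is also one satisfying the second condition, with $\Delta=\sigma k^{1/t}/\sqrt2$, on which every classifier errs with probability at least $(1-1/k)/2$.*

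*Proof.* Take $\mu_j=ae_j\in\mathbb R^k$. For the first claim, let the noise have independent coordinates with density $e^{-|x|}/2$. It satisfies the condition with $\sigma=4$. Each component has density at most $e^a$ times that of the noise, so any classifier succeeds with probability at most $e^a/k$. Choose $a=\frac12\ln k$.

For the second claim, let $W=ae_{I'}-\mathbb E\,ae_{I'}$, where $I'$ is uniform and independent of $I$. The condition holds with $\sigma=2ak^{-1/t}$, and the observation is symmetric in $I$ and $I'$. ∎

## A Toolkit

### A.1 Linear algebra

**Lemma A.1.** *Let $Q\succeq0$ have rank at most $k$, and let $\hat Q$ be symmetric with $\|\hat Q-Q\|\le\epsilon$. If $z$ is orthogonal to the top $k$ eigenvectors of $\hat Q$, then $z^\top Qz\le2\epsilon\|z\|^2$.*

*Proof.* By Weyl's inequality, the $(k+1)$-st eigenvalue of $\hat Q$ is at most $\epsilon$. ∎

**Lemma A.2.** *Given at most $k$ vectors $x_j$, a tensor $A$ of order $s$, and $\gamma>0$, there are coefficients $\alpha_l$ with $\sum_l|\alpha_l|\le\sqrt k\|A\|_F/\gamma$ such that, for every $j$,*
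$$\Big|\langle A,x_j^{\otimes s}\rangle-\sum_l\alpha_l\langle x_l,x_j\rangle^s\Big|\le\gamma\|A\|_F .$$

*Proof.* Let $\Phi$ have columns $x_j^{\otimes s}$, and put $\alpha=(\Phi^\top\Phi+\gamma^2\mathrm{Id})^{-1}\Phi^\top A$. The singular value decomposition gives $\|\alpha\|_2\le\|A\|_F/\gamma$. The vector of errors equals $\gamma^2\alpha$. ∎

### A.2 Deferred proofs

*Proof of Lemma 3.2.* In the first case, $(x/L)^4\le e^{(x-L)/\sigma}$ for $x\ge L$. So the left side of (3.1) is at most $(2/e)^{20m}\le2^{-m}$. In the second case, it is at most $\mathbb E(X_u/L)^t\le(20m\sigma/L)^t$, by Minkowski's inequality. The third case is the first with $\sigma=2/\sqrt m$. ∎

*Proof of Lemma 3.3.* Draw $n$ samples $Y_r$ and $n$ fresh copies $W'_r$ of the noise. Let $\hat w_j$ be the empirical frequency of label $j$, and let $\bar W_j$ be the average noise in its samples. Then
$$\frac1n\sum_r\big(Y_rY_r^\top-W'_rW_r'^\top\big)=\sum_j\hat w_j(\mu_j+\bar W_j)(\mu_j+\bar W_j)^\top+E,$$
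where
$$E=\frac1n\sum_r\big(W_rW_r^\top-W'_rW_r'^\top\big)-\sum_j\hat w_j\bar W_j\bar W_j^\top .$$
The matrix $E$ does not involve the means, and $\mathbb E\langle u,W\rangle^4\le2L^4$ for unit $u$. By Chebyshev's inequality, $n=\mathrm{poly}(d)2^{O(m)}$ samples ensure, with probability at least $1-2^{-m}$, that
$$\hat w_j\ge\frac1{2k},\qquad\|\bar W_j\|\le\frac{2^{-m}L}2,\qquad\|E\|\le\frac{4^{-m}L^2}{100k}.$$
By Lemma A.1, every $\mu_j+\bar W_j$ is within $2^{-m}L/5$ of the span of the top $k$ eigenvectors of the left side. ∎

*Proof of Lemma 3.4.* Let $\mathrm{Ch}_s$ be the Chebyshev polynomial of degree $s$. Define $\phi(j)=p(\|x_j\|^2)$, where
$$p(z)=\mathrm{Ch}_s\Big(\frac{1+\delta^2-2z}{1-\delta^2}\Big)\Big/\,\mathrm{Ch}_s\Big(\frac{1+\delta^2}{1-\delta^2}\Big).$$
The denominator is at least $1$ and at least $\frac12\big(\frac{1+\delta}{1-\delta}\big)^s\ge\frac12e^{2s\delta}$. The numerator is bounded by $1$ on $[\delta^2,1]$ and is decreasing on $[0,\delta^2]$. This gives the pointwise claims.

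Factoring $\mathrm{Ch}_s$ over its roots in $[-1,1]$ gives $\|p\|_1\le2^s(16/3)^s\le11^s$. Finally, $\|x_j\|^{2r}=\langle\Pi_r,x_j^{\otimes2r}\rangle$, where $\Pi_r$ is the orthogonal projector onto the span of the tensors $x_l^{\otimes r}$, $l\in J$. This projector has Frobenius norm at most $\sqrt k$. ∎

## B Proof of the degree reduction theorem

Put $\eta=2^{-m}$, $B=2^{m/2}$ and $R_j=\|\mu_j-c\|$. The constants $C$ in this appendix do not depend on $C_0$.

### B.1 Statistics and multiplication

For $S\subseteq[N]$, write $Y_S=\mu_I+\sum_{l\in S}Z_l$. For $9m\le n\le10m$, a *statistic of level $n$* is a function $f(y;z_1,\dots,z_{N-n})$ that is symmetric in the $z$'s. For $|S|=n$, define
$$f[S]=f\big(Y_S;(Z_l)_{l\notin S}\big),\qquad\bar f(j)=\mathbb E\big[f[S]\mid I=j\big],\qquad\|f\|^2=\mathbb Ef[S]^2 .$$
The last two quantities do not depend on $S$.

Our initial statistic has level $10m$ and is given by
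$$f^0(y)=\mathbf 1\big\{\langle y-c,c'-c\rangle\le2\rho\|c'-c\|\text{ for all }c'\in\mathcal C\big\}.$$
Set $\omega_j=\overline{f^0}(j)$. For central $i$, a constraint can fail only if $X_u>\rho$ in its direction $u$. Hence $\omega_i\ge1-|\mathcal C|\eta\ge1/2$.

For $j\notin J$, choose $c'\in\mathcal C$ within $\rho$ of $\mu_j$, and let $u_j$ be the unit vector along $c'-c$. Then $\langle\mu_j-c,u_j\rangle\ge R_j-2\rho$. Since $R_j>10\rho$, all values $f^0[S]$ vanish on the event $\{I=j,\ X_{u_j}<R_j/2\}$. Call a statistic *local* if it has this vanishing property for every $j\notin J$. By (3.1), a local statistic bounded by $B$ satisfies
$$|\bar f(j)|\le B\eta\,(2L/R_j)^4\qquad(j\notin J).\tag{B.1}$$

For $v=(v_0,u)\in\mathbb R\times\mathbb R^d$, let $\ell_v(x)=v_0+\langle u,x-c\rangle/\rho$. Call $v$ *admissible* if $|v_0|\le1$ and $\|u\|\le1$. For $f$ of level $n+1$, define a statistic of level $n$ by
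$$(\ell_v\star f)[S]=\frac1{N-n}\sum_{l\notin S}\ell_v(Y_S-nZ_l)\,f[S\cup\{l\}].$$
This operation is bilinear in $v$ and $f$, and it preserves locality.

**Lemma B.1.** *Let $f$ be local and bounded by $B$, and let $v$ be admissible. Then*
$$\overline{\ell_v\star f}(j)=\ell_v(\mu_j)\bar f(j),\qquad\|\ell_v\star f\|\le C(\|f\|+1),\qquad\mathbb E(\ell_v\star f)[S]^4\le CB^4 .$$

*Proof.* We have $Y_S-nZ_l=\mu_I+\sum_{l'\in S}(Z_{l'}-Z_l)$. Swapping $Z_l$ with $Z_{l'}$ preserves the joint distribution and the value $f[S\cup\{l\}]$, but it negates $Z_{l'}-Z_l$. This proves the identity.

For the bounds, let $\hat u$ be a unit vector parallel to $u$, and let $X=X_{\hat u}$. Put $a_{S,l}=|\ell_v(Y_S-nZ_l)|$. Then
$$a_{S,l}\le1+\big(R_I+X+n|\langle\hat u,Z_l\rangle|\big)/\rho .$$
Let $\Gamma=1+(R_I+2X)/\rho$. For fixed $S$, the average of $a_{S,l}$ over $l\notin S$ is at most $\Gamma$, because $n\le N-n$. For a fixed set $S'$ of size $n+1$, the average of $a_{S'\setminus\{l\},l}$ over $l\in S'$ is also at most $\Gamma$. By Cauchy–Schwarz, we have pointwise
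$$\operatorname*{avg}_S\,(\ell_v\star f)[S]^2\le\Gamma\operatorname*{avg}_{S,\;l\notin S}a_{S,l}\,f[S\cup\{l\}]^2\le\Gamma^2\operatorname*{avg}_{S'}f[S']^2 .$$

Let $M=X/L$ if $I\in J$, and $M=\max\{X,X_{u_I}\}/L$ otherwise. By locality, either all values $f[S']$ vanish, or $\Gamma\le11+4M\le15\max\{1,M\}$. Moreover, $\mathbb E[M^4\mathbf 1\{M>1\}]\le2\eta$. Therefore
$$\|\ell_v\star f\|^2\le225\big(\|f\|^2+2\eta B^2\big)=225\big(\|f\|^2+2\big).$$
The fourth moment bound follows in the same way from $|(\ell_v\star f)[S]|\le\Gamma B$. ∎

### B.2 Inner products of profiles

Let $f,f'$ be square-integrable statistics of level $n$. Evaluate them at $S=[n]$ on two copies of $(I,Z_1,\dots,Z_N)$ that share $I$ and $Z_1,\dots,Z_r$ and are otherwise independent. Let $H(r)$ be the expectation of the product. We want to estimate
$$H(0)=\sum_jw_j\bar f(j)\bar f'(j).$$
For $r\ge m$, the two evaluations can be simulated from one mixture sample and fresh noise.

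**Lemma B.2.** *There are explicit numbers $\alpha_m,\dots,\alpha_{2m}$, depending only on $m$, with $\sum_r|\alpha_r|\le9^m$ and*
$$\Big|H(0)-\sum_{r=m}^{2m}\alpha_rH(r)\Big|\le\eta\,\|f\|\,\|f'\| .$$

*Proof.* Condition on $I$ and average over $Z_{n+1},\dots,Z_N$. Then $f$ and $f'$ become symmetric functions of $Z_1,\dots,Z_n$. Write their Hoeffding decompositions as $\sum_{A\subseteq[n]}f_A$ and $\sum_{A\subseteq[n]}f'_A$. Each term depends only on the variables in $A$ and has mean zero in each of them.

By symmetry, $\beta_s=\mathbb E[f_Af'_A]$ depends only on $s=|A|$, where the expectation now includes $I$. Orthogonality and Cauchy–Schwarz give
$$H(r)=\sum_s\binom rs\beta_s,\qquad\sum_s\binom ns|\beta_s|\le\|f\|\|f'\| .$$
Let $\mathsf S$ be the shift $r\mapsto r+1$, and let $\mathsf D=\mathsf S-1$. Then $\mathsf D^pH(r)=\sum_s\binom r{s-p}\beta_s$. Vandermonde's identity gives $\binom ns\ge\binom r{s-p}\binom{n-r}p$. Hence, for $r+p\le n$,
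$$|\mathsf D^pH(r)|\le\|f\|\|f'\|\Big/\binom{n-r}p .$$

Expanding $1=(\mathsf S-\mathsf D)^{2m}$ yields
$$H(0)=\sum_{p=0}^{2m}(-1)^p\binom{2m}p\,\mathsf D^pH(2m-p).$$
The terms with $p\le m$ involve only $H(m),\dots,H(2m)$, and they define the $\alpha_r$. Their coefficients have total size at most $\sum_p\binom{2m}p2^p\le9^m$. For $p>m$, the bound $n\ge9m$ gives $\binom{n-2m+p}p\ge\binom{8m}m\ge8^m$. So these terms contribute at most $4^m8^{-m}\|f\|\|f'\|$. ∎

### B.3 Raising the degree

We maintain an $\mathbb R^k$-valued local statistic $F$ with $\|F\|_2\le B$ pointwise and $\mathbb EFF^\top\preceq\mathrm{Id}$. Initially $F=(f^0,0,\dots,0)$. Each step lowers the level by one and has two parts.

**Expansion.** Form the statistic $G=(\ell_{e_a}\star F)_{a=0}^d$, with values in $\mathbb R^{d+1}\otimes\mathbb R^k$. Apply Lemma B.1 to $\langle b,F\rangle/\|b\|$. For admissible $v$ and all $b\in\mathbb R^k$, it gives
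$$\bar G(j)=(1,\xi_j)\otimes\bar F(j),\qquad\|\langle v\otimes b,G\rangle\|\le C\|b\| .\tag{B.2}$$
Let $P=\mathbb EGG^\top$ and $Q=\sum_jw_j\bar G(j)\bar G(j)^\top$. We estimate $P$ by its empirical average plus $2\,\mathrm{Id}$. We estimate $Q$ by the symmetrized empirical version of the combination in Lemma B.2.

The dimension of $G$ and the fourth moments of its coordinates are $2^{O(m)}$. By Chebyshev's inequality, $2^{O(m)}$ fresh samples make the sampling errors at most $\eta$ in operator norm, except with probability $2^{-4m}$. The bias of $z^\top\hat Qz'$ is at most $\eta\sqrt{z^\top Pz}\sqrt{z'^\top Pz'}$. Consequently,
$$P+\mathrm{Id}\preceq\hat P\preceq P+3\,\mathrm{Id},\qquad\big\|\hat P^{-1/2}(\hat Q-Q)\hat P^{-1/2}\big\|\le\eta .\tag{B.3}$$
By (B.2), we also have $\|\hat P^{1/2}(v\otimes b)\|\le C\|b\|$ for admissible $v$.

**Compression.** Let the columns of $U$ be the top $k$ orthonormal eigenvectors of $\hat P^{-1/2}\hat Q\hat P^{-1/2}$. Define
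$$\tilde F=U^\top\hat P^{-1/2}G,\qquad F'=\tilde F\cdot\mathbf 1\{\|\tilde F\|_2\le B\}.$$
The new statistic $F'$ is local and bounded by $B$, and $\mathbb EF'F'^\top\preceq\mathbb E\tilde F\tilde F^\top\preceq\mathrm{Id}$.

Since $Q$ has rank at most $k$ and $w_j\ge1/k$, Lemma A.1 gives
$$\|(\mathrm{Id}-UU^\top)\hat P^{-1/2}\bar G(j)\|\le\sqrt{2k\eta}.$$
The truncation changes the conditional expectation given $I=j$ by at most $k\,\mathbb E\|\tilde F\|_2^2/B\le k^2/B$. For admissible $v$, the vector $b'=U^\top\hat P^{1/2}(v\otimes b)$ therefore satisfies $\|b'\|\le C\|b\|$ and
$$\big|\langle b',\bar F'(j)\rangle-\ell_v(\mu_j)\langle b,\bar F(j)\rangle\big|\le Ck^22^{-m/2}\|b\| .$$

Perform $T$ such steps, and call the result $F$. On $J$ we have $|\ell_v(\mu_j)|\le11$ for admissible $v$. By induction, for all admissible $v_1,\dots,v_T$ there is $b$ with
$$\|b\|\le C^T,\qquad\Big|\langle b,\bar F(j)\rangle-\omega_j\prod_{s=1}^T\ell_{v_s}(\mu_j)\Big|\le C^Tk^22^{-m/2}\quad(j\in J).\tag{B.4}$$

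Finally, perform one more expansion. All levels remain at least $9m$, because $T+1\le m$. To evaluate a statistic at $S=[n]$, we compute the values of its predecessors on the supersets of $S$, largest first. Each $Y_{S'}$ with $S'\supseteq S$ is computable from the mixture sample and our own noise. There are at most $2^{20m}$ such sets, so the whole procedure takes time $2^{O(m)}$.

### B.4 Completing the proof

*Proof of Theorem 4.1.* For a polynomial $h$ of degree at most 2, define
$$M(h)=\sum_{j\in J}w_jh(\xi_j)\bar F(j)\bar F(j)^\top .$$
By (B.2), $M(h)$ is a linear combination of the $k\times k$ blocks of the last matrix $Q$, apart from the terms with $j\notin J$. By (B.1), those terms contribute at most $B^2\eta^2=\eta$ to each block. By (B.3), each block is estimated within $C\eta$. We thus obtain symmetric matrices $\hat M(h)$ with
$$\|\hat M(h)-M(h)\|\le C\eta\|h\|_1 .\tag{B.5}$$
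We also estimate $\mathbb EF$ by sampling. By (B.1), this determines $\sum_{j\in J}w_j\bar F(j)$ within $2\cdot2^{-m/2}$. Altogether, the estimates fail with probability at most $(T+2)2^{-4m}\le2^{-3m}$.

Let $V$ be the span of the eigenvectors of $\hat M(1)$ with eigenvalue at least $2^{-m/2}$. Define
$$\mathcal V=\big\{(\langle b,\bar F(j)\rangle)_{j\in J}:b\in V\big\}.$$

*Property 1.* Let $q$ be simple at a central $i$. Apply Lemma A.2, with $\gamma=2^{-m/16}$, to each tensor in its representation. Up to error $2^{m/100-m/16}\le2^{-m/20}$ on $J$, the function $q$ is a linear combination of the functions $j\mapsto\langle x_l,x_j\rangle^s$ with $s\le T$. The coefficients have total size at most $\sqrt k\,2^{m/100+m/16}$.

The affine function $x\mapsto\langle x_l,x-\mu_i\rangle/(11\rho)$ equals $\ell_v$ for an admissible $v$, and so does the constant $1$. Hence (B.4) applies to every term of the combination. For large $C_0$ we have $C^T\sqrt k\le2^{m/20}$. Summing gives $b$ with
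$$\|b\|\le2^{m/8},\qquad|\langle b,\bar F(j)\rangle-\omega_jq(j)|\le2\cdot2^{-m/20}\quad(j\in J).$$
For $b''\perp V$, (B.5) gives $b''^\top M(1)b''\le2\cdot2^{-m/2}\|b''\|^2$. Replacing $b$ by its projection onto $V$ therefore changes each $\langle b,\bar F(j)\rangle$ by at most $\sqrt{2k}\,2^{-m/8}$. The total error is at most $2^{-m/25}$.

*Property 2.* Let $n$ be the level of $F$, and let $b$ be the projected vector. Define $\psi(y)$ as the expectation of $\langle b,F[[n]]\rangle$ over $Z_{m+1},\dots,Z_N$, with $Y_{[m]}=y$ fixed. Then $|\psi|\le2^{m/8}B\le2^m$ and $\mathbb E\psi(\mu_j+W)=\langle b,\bar F(j)\rangle$ for every $j$. For $j\notin J$, (B.1) bounds this by $2^{m/8}B\eta\le2^{-m/5}$.

*Property 3.* Minimize $b^\top\hat M(h)b$ over $b\in V$ subject to $b^\top\hat M(1)b=1$. This is a generalized eigenvalue problem. Every feasible $b$ has $\|b\|^2\le2^{m/2}$. By (B.5), $b^\top M(1)b=1\pm C2^{-m/2}$. Since $|h(\xi_j)|\le100\|h\|_1$ on $J$, it follows that
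$$\Big|\,b^\top\hat M(h)b-\frac{b^\top M(h)b}{b^\top M(1)b}\,\Big|\le C2^{-m/2}\|h\|_1 .$$
The quotient equals $\mathbb E_gh(\xi_j)$, where $g_j=\langle b,\bar F(j)\rangle/\sqrt{b^\top M(1)b}$. This proves approximate optimality and the accuracy of the reported value. Applying the same estimate to the coordinate functions gives $\mathbb E_g\xi_j$ within $C\sqrt k\,2^{-m/2}$. The inner product of $b$ with our estimate of $\mathbb EF$ gives $\sum_jw_jg_j$ within $C2^{-m/4}$. For large $C_0$, all these errors are within the stated bounds. ∎
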